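# Graphs with no $K_t$ minor are $(2+o(1))t$-colourable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with no $K_t$ minor has chromatic number at most $(2+o(1))t$. This is an asymptotic integral version of the Reed–Seymour theorem on fractional colouring. The best previous bound was $200t$. We also show that the asymptotically optimal constant in the linear Hadwiger theorem is determined by graphs on at most $t^{1+c}$ vertices, for any fixed $c>0$.

## 1. Introduction

Let $\operatorname{had}(G)$ be the largest order of a complete minor of $G$. Hadwiger conjectured in 1943 that $\chi(G)\le \operatorname{had}(G)$. For $K_t$-minor-free graphs, the $O(t\sqrt{\log t})$ bound of Kostochka [7] and Thomason [19] was improved by Norin, Postle and Song [11]. Delcourt and Postle [4] then obtained $O(t\log\log t)$, and Liu and Luo [9] obtained $O(t\log\log\log t)$.

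Norin and Steiner [12] and OpenAI [14] proved linear bounds. The best known bound is $\chi(G)\le 200\operatorname{had}(G)$, due to Postle and Wood [15]. In the other direction, OpenAI [13] disproved Hadwiger's conjecture, and Ryan showed that the ratio $\chi/\operatorname{had}$ can approach $3/2$ (see [15]). Postle and Wood propose determining the best constant as the natural replacement for the conjecture.

The benchmark is the 1998 theorem of Reed and Seymour [16] that the *fractional* chromatic number is at most $2\operatorname{had}(G)$. For ordinary colouring, even on at most $t(\log t)^{1/2-\varepsilon}$ vertices, the best bound was $(4+\varepsilon)t$ [12]. We match the fractional bound asymptotically for all graphs.

**Theorem 1.** *For every $\varepsilon>0$ and all sufficiently large $t$, every $K_t$-minor-free graph is $(2+\varepsilon)t$-colourable.*

This follows from the next two theorems, taking $c=1/200$.

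**Theorem 2.** *Every $n$-vertex graph satisfies $\chi(G)\le 2\operatorname{had}(G)+O(n^{199/200})$.*

**Theorem 3.** *Let $C\ge 3/2$ and $c>0$. Suppose that, for all large $t$, every $K_t$-minor-free graph on at most $t^{1+c}$ vertices is $Ct$-colourable. Then every $K_t$-minor-free graph is $(C+o(1))t$-colourable.*

The reduction to small graphs in [4] loses a large constant factor, whereas Theorem 3 loses nothing asymptotically. We also obtain the following. The previous list-colouring bound was $219t$ [15].

**Corollary 4.** *Graphs with no odd $K_t$ minor are $(4+o(1))t$-colourable. For large $t$, graphs with no $K_t$ minor are $20t$-choosable.*

All these results require very large $t$, and the gap between $3/2$ and $2$ remains open.

**Method.** For Theorem 2 we run the parity argument of Reed and Seymour as a colouring algorithm. It naturally produces a clique minor in which each vertex may be used twice. Suitable random choices make the shared vertices replaceable, so that half of the branch sets can be made disjoint.

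For Theorem 3 we find a small set whose neighbourhood is almost one or two cliques in a minor of the rest of the graph. The alternative between many pieces with common attachments and a long linear structure is familiar from [2, 5].

## 2. Notation and tools

Logarithms are natural, and we omit inessential rounding. For a vertex set $A$, let $N(A)$ be the set of vertices outside $A$ with a neighbour in $A$. Put $N[A]=A\cup N(A)$ and $\partial A=|N(A)|$. The function $\partial$ is submodular.

A *separation* partitions the vertices into a *separator* and two *sides*, with no edge between the sides. Its *order* is the size of the separator.

A *model* of order $s$ consists of $s$ disjoint, connected, pairwise adjacent *branch sets*. It is *rooted* at an $s$-set $Z$ if each branch set contains one vertex of $Z$. When a set $X$ is deleted, the branch sets avoiding $X$ are *intact*. They all lie in one component of the remaining graph.

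Besides standard flow theorems and concentration inequalities, we use three facts about an $n$-vertex $K_t$-minor-free graph.

* **(F1)** It has $O(nt\sqrt{\log t})$ edges [7, 19].
* **(F2)** For every set $Z$, only $O(|Z|\log t)$ vertices outside $Z$ have at least $1.1t$ neighbours in $Z$. This follows from the bound $e(A,B)\le O(t\sqrt{|A||B|\log t})+(t-2)(|A|+|B|)$ for disjoint $A,B$, due to Norin and Postle [10].
* **(F3)** It has a separation of order at most $t^{3/2}\sqrt n$ whose sides have at most $2n/3$ vertices each [1].

The next lemma is a variant of [17, (5.3)], with the same proof.

**Lemma 5.** *Let $Z$ be a set of $z$ vertices in a graph $G$ with a model of order $2z$. If no set of fewer than $z$ vertices separates $Z$ from an intact branch set, then $G$ has a model rooted at $Z$.*

*Proof.* We use induction on $|V(G)|+|E(G)|$ under weaker assumptions on the disjoint nonempty sets $B_1,\dots,B_{2z}$. Each is connected or has a vertex of $Z$ in every component, and any two are adjacent or both meet $Z$. We may then assume that $Z$ is stable.

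Suppose a $z$-set $S\ne Z$ separates $Z$ from an intact $B_i$. Let $P$ be the union of the components of $G-S$ meeting $Z$. By Menger's theorem, $G[P\cup S]$ has $z$ disjoint $Z$–$S$ paths. The sets $B_j\setminus P$ are nonempty, since $B_i$ is adjacent to all the others. They satisfy the hypotheses in $G-P$ with $S$ in place of $Z$, so induction applies.

Otherwise, contracting an edge that does not join two distinct sets $B_j$ preserves the hypotheses. So assume there is no such edge. The sets $B_j$ missing $Z$ are now singletons forming a clique of size at least $z$, and all other $B_j$ lie in $Z$. König's theorem matches $Z$ into this clique. ∎

A set $Q$ is *$(s,\nu)$-unbreakable* in a graph if no separation of order at most $s$ has at least $\nu$ vertices of $Q$ on each side.

**Lemma 6.** *Every vertex set $A$ with $|A|\ge\nu>0$ contains disjoint, pairwise nonadjacent, $(s,\nu)$-unbreakable sets $Q_1,\dots,Q_M$, each of size at least $\nu$, with*
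$$\sum|Q_i|\ge |A|-Ms,\qquad \sum\partial Q_i\le\partial A+2Ms.$$

*Proof.* Start with the single part $A$. If a separation with separator $S$ and sides $B_1,B_2$ breaks a part $Q$, replace $Q$ by $Q\cap B_1$ and $Q\cap B_2$. Since $N(Q\cap B_i)\subseteq (N(Q)\cap B_i)\cup S$, this loses at most $s$ vertices and adds at most $2s$ to the total boundary. ∎

## 3. Proof of Theorem 2

Let $n$ be large and put $\beta=n^{-1/100}$. Repeatedly removing stable sets of size at least $1/\beta$ costs at most $\beta n$ colours. So assume that $|V(G)|\le n$ and $\alpha(G)\le1/\beta$.

### 3.1 A random move

Let $D\subseteq V(G)$ satisfy $|D|\ge\beta n$, and suppose $e(D_1,D_2)>\beta|D_1||D_2|$ for every partition of $D$ into two nonempty sets. Let $N_1,\dots,N_r$, where $r\le n$, be vertex sets with $|N_i\cap D|\ge\beta|D|$. A *move* is one of the following.

* A *creation* is a nonempty set $T\subseteq D$ that induces a connected bipartite graph and meets every $N_i$.
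* An *exchange* consists of indices $i\ne j$ and an induced path $p_1\dots p_{2s}$ in $D$ that meets $N_i$ exactly in $p_1$ and meets $N_j$ exactly in $p_{2s}$.

For an exchange put $\Gamma(p_a)=N(p_{a-1})\cap N(p_{a+1})$, reading $N(p_0)$ as $N_i$ and $N(p_{2s+1})$ as $N_j$. Thus $p_a\in\Gamma(p_a)$. For a vertex set $F$, call $p_a$ *$F$-bad* if $p_a\notin F$ and $|\Gamma(p_a)\setminus F|\le n^{2/3}$.

**Lemma 7.** *There is a distribution on moves such that, for every $F$, the probability of an exchange with an $F$-bad vertex is at most $n^{-1/6}$.*

*Proof.* If $r=0$, create a single vertex. Otherwise let $m=\beta^{-3}$, and sample $w_1,\dots,w_m$ independently and uniformly from $D$. With probability $1-o(1)$ the samples are distinct and their set $W$ meets every $N_i$.

The set $W$ is also connected with probability $1-o(1)$. To see this, start with $A=N[w_1]\cap D$, which has size at least $\beta|D|$. Whenever the next sample lies in $A$, add its neighbours in $D$ to $A$. Each step multiplies $|D\setminus A|$ by at most $1-\beta^2$ in expectation. Hence with probability $1-o(1)$ a connected subset of $W$ dominates $D$.

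Call a set *full* if one of its components meets every $N_i$. For $b=1,\dots,m$, delete $w_b$ if the current set remains full without it. Write $W=W_0,W_1,\dots,W_m=T$ for the resulting sets. Outside the exceptional events above, $T$ is a minimal full set and is therefore connected.

*Claim.* For each $a$ there is a set $J_a$ of at most $m^2$ indices, determined by the samples other than $w_a$, with the following property. If $|T|\ge2$ and $w_a$ is a non-cut vertex of $T$, then $N_i\cap T=\{w_a\}$ for some $i\in J_a$.

Let $W'_b$ be the set after step $b$ when the same pruning is applied to $W-w_a$. Suppose $w_a\in T$, and take the least $s$ for which $W_s-w_a$ is not full. Then $W_b-w_a=W_b'$ for all $b<s$. Indeed, before step $s$ every successful deletion also succeeds without $w_a$, and every failed deletion also fails without it.

Thus $W_s-w_a$ equals $W-w_a$ or $W'_{s-1}-w_s$ for some $s\ne a$. These are $m$ sets determined by the other samples. For each component of each of them, put into $J_a$ the least $i$ such that the component misses $N_i$, if there is one. If $T-w_a$ is connected, it lies in a component of the non-full set $W_s-w_a$. This proves the claim.

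If $T$ is bipartite, output the creation $T$. Otherwise we use the parity argument of [16]. Take a non-bipartite block $B$ of $G[T]$. For $v\in V(B)$, let $P_v$ be a shortest path from $v$ to a farthest vertex in its component of $G[T]-E(B)$. This path ends at a non-cut vertex of $T$.

Some edge $uv$ of $B$ has $|P_u|\equiv|P_v|\pmod 2$. Then $P_u\cup P_v$ induces a path with an even number of vertices between two non-cut vertices. Output this exchange, with the indices given by the claim.

If $w_a$ is on the path, then $\Gamma(w_a)$ belongs to a family of at most $2m^3$ sets determined by the other samples. So the probability of an $F$-bad vertex is at most $2m^4n^{2/3}/(\beta n)=o(n^{-1/6})$. Finally, condition on avoiding the exceptional events. ∎

### 3.2 The colouring

We maintain disjoint stable sets $Y_i$, called *classes*, a set of discarded vertices, and a partition of the remaining vertices into *zones*. Each zone has a list of classes. Initially $V(G)$ is one zone with an empty list. While there is a nonempty zone $D$, apply the first applicable rule.

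1. If $|D|<\beta n$, discard $D$.
2. If $D$ has a partition into nonempty sets with $e(D_1,D_2)\le\beta|D_1||D_2|$, split it. Both new zones inherit the list.
3. If a listed class has fewer than $\beta|D|$ neighbours in $D$, remove it from the list.
4. Make a random move from Lemma 7, with $N_i=N(Y_i)$ for the listed classes.
   * In a creation, the sides of $T$ become two new *twin* classes, or one class if $|T|=1$, and are added to the list.
   * In an exchange, $p_2,p_4,\dots$ join $Y_i$, and $p_1,p_3,\dots$ join $Y_j$.

Classes remain stable. Let $M$ be the largest length of a list. Call two classes *rivals* if they ever share a list. Rivals already share a list just after the later one is created, so each class has fewer than $M$ earlier rivals.

After the process ends, colour the classes in order of creation from $M+\sqrt\beta n$ colours. Each chooses uniformly among the colours not used by earlier rivals. Two classes then receive the same colour with probability at most $1/(\sqrt\beta n)$.

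Consider an edge $uv$ between non-rival classes, with $u\in Y_i$ placed before $v$. Either Rule 2 cut this edge, or $v$ was a neighbour of $Y_i$ when Rule 3 removed $Y_i$ from the list of its zone. Rule 2 cuts at most $\beta n^2/2$ edges in total. The zones from which a fixed class is removed are disjoint, so Rule 3 accounts for at most $\beta n^2$ pairs $(Y_i,v)$.

Hence some colouring becomes proper after $O(\sqrt\beta n)$ vertices receive new colours. The discarded vertices span at most $\beta n^2$ edges, so they need $O(\sqrt\beta n)$ colours. Therefore
$$\chi(G)\le M+O(n^{199/200}).\tag{1}$$

### 3.3 The minor

Let $X$ be the set of vertices placed by exchanges. The *owner* of $p\in X$ is the class it joined. Its *client* is the other class in that exchange. Each class is the owner of at most $1/\beta$ vertices of $X$ and the client of equally many.

Let $\mathcal F$ consist of all unions of at most $n^{1/3}$ sets of the form $N(Y)\cap N(v)$ with $|Y|\le1/\beta$. Then $\log|\mathcal F|\le n^{0.35}$. There are at most $n$ moves, each with at most $2/\beta$ vertices. By Lemma 7, Chernoff's inequality and a union bound, some run has at most $n^{0.85}$ $F$-bad vertices for every $F\in\mathcal F$. Fix this run and a list of length $M$.

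Independently for each creation, declare a random one of its twins *real*. A class without a twin is real with probability $1/2$. By Hoeffding's inequality we can arrange the following.

* At least $M/2-n^{3/4}$ classes on the fixed list are real.
* For every $F\in\mathcal F$, the number of vertices of $X\cap F$ with a real client, and the number with a non-real owner, are both $|X\cap F|/2\pm n^{3/4}$.

Let $P\subseteq X$ be any set of vertices with real clients. Starting from $F=\emptyset$, repeatedly add a set $\Gamma(p)$ with $p\in P$ and $|\Gamma(p)\setminus F|>n^{2/3}$. At the end $F\in\mathcal F$, and every vertex of $P\setminus F$ is $F$-bad. So $\bigcup_{p\in P}\Gamma(p)$ contains at least $|P|-2n^{0.85}$ vertices of $X$ with non-real owners.

By Hall's theorem, all but $2n^{0.85}$ of the vertices $p$ with real clients receive distinct *substitutes* in $\Gamma(p)\cap X$ with non-real owners.

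Take each real listed class $Y$ for which all vertices with client $Y$ have substitutes. Form a set from $Y$, these substitutes, and the set $T$ that created $Y$. The resulting sets are disjoint. They are connected, by induction over the exchanges and the definition of $\Gamma$. They are pairwise adjacent, since the creation of the later class met the neighbourhood of the earlier one.

Thus $\operatorname{had}(G)\ge M/2-3n^{0.85}$, and (1) proves Theorem 2. ∎

## 4. Reducible sets

Given $t,\varepsilon,d$, a nonempty vertex set $Q$ in a graph $H$ is *reducible* if there are sets $S_1,S_2$ and disjoint connected sets $B_v\ni v$ in $H-Q$, for $v\in S_1\cup S_2$, such that:

* $|N(Q)\setminus(S_1\cup S_2)|\le\varepsilon t$;
* for each $i$, the sets $B_v$ with $v\in S_i$ are pairwise adjacent;
* every path in $H[Q]$ from a neighbour of $S_1\setminus S_2$ to a neighbour of $S_2\setminus S_1$ has length at least $d$.

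**Theorem 8.** *Fix $\varepsilon,c>0$ and $d$, and let $t$ be large. Let $G$ be $K_t$-minor-free with minimum degree at least $(3/2+\varepsilon)t$. Then there are sets $U$ and $Q$ such that $\Delta(G[U])<t^{0.9}$, $|Q|\le t^{1+c}$, and $Q$ is reducible in $G-E(G[U])$.*

*Proof of Theorem 3.* Let $G$ be a vertex-minimal $K_t$-minor-free graph that is not $(C+3\varepsilon)t$-colourable. Apply Theorem 8 with $c/2$ in place of $c$ and with $d=2\lceil (C+1)/\varepsilon\rceil$. Put $H=G-E(G[U])$, and let $\phi$ be a $(C+3\varepsilon)t$-colouring of $G-Q$.

Let $P$ be the set of colours absent from $N_H(Q)\setminus(S_1\cup S_2)$, so $|P|\ge(C+2\varepsilon)t$. We will colour $Q$ from $P$. We may therefore drop from $S_1,S_2$ the vertices with other colours.

Contracting the sets $B_v$ makes each $S_i$ a clique. Contract also the edges of these cliques whose ends have the same $\phi$-colour, and retain only these vertices and $Q$. This minor has at most $t^{1+c}$ vertices. A $Ct$-colouring of it gives a map $\psi$ on $Q\cup S_1\cup S_2$ that partitions each $S_i$ exactly as $\phi$ does.

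Add $t^{0.9}$ extra colours to the palette of $\psi$. Choose injections $\pi_0,\pi_d$ from this palette to $P$, with $\pi_0\psi=\phi$ on $S_1$ and $\pi_d\psi=\phi$ on $S_2$.

We interpolate by injections $\pi_0,\pi_1,\dots,\pi_d$. At least $\varepsilon t$ values are always unused. Choose up to $\varepsilon t$ colours not yet at their final values. In one step, move the colours occupying these final values to other unused values. In the next step, move the chosen colours to their final values. Repeating this takes at most $d$ steps. We have $\pi_a(x)\ne\pi_{a+1}(y)$ whenever $x\ne y$, and the colours in $\psi(S_1\cap S_2)$ never move.

For $v\in Q$, let $a(v)$ be its distance in $H[Q]$ from the neighbours of $S_1\setminus S_2$, truncated at $d$. Give $v\in Q\setminus U$ the colour $\pi_{a(v)}(\psi(v))$. Give $v\in Q\cap U$ the image under $\pi_{a(v)}$ of an extra colour, greedily avoiding its fewer than $t^{0.9}$ neighbours in $U$. This properly extends $\phi$ to $G$, a contradiction. ∎

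*Proof of Corollary 4.* Steiner [18] showed that a colouring bound $f(t)$ for $K_t$-minor-free graphs gives the bound $2f(t)$ for graphs with no odd $K_t$ minor. This gives the first statement.

For the second, apply Theorem 8 to a minimal counterexample, with $\varepsilon=1/100$, $c=1/5$ and $d=1$. Since $|S_i|<t$, each vertex of $Q$ has at most $1.02t$ neighbours outside $Q$. By [15, Proposition 5.1], for large $t$ every $K_t$-minor-free graph on at most $t^{6/5}$ vertices is $\lceil18.627t\rceil$-choosable. So a list colouring of $G-Q$ extends. ∎

The rest of the paper proves Theorem 8. We may assume $\varepsilon\le1/100$ and $c\le1/200$. Put
$$\ell=\log t,\qquad \rho(A)=\frac{|A|}{\partial A+t}.$$

## 5. Passing to a small subgraph

The routing in the next proof is in the spirit of [8].

**Lemma 9.** *Let $\ell\le\lambda\le t^{0.01}$. In a $K_t$-minor-free graph, let $A$ be a set of vertices of degree at least $3t/2$ with $\rho(A)\ge8\lambda$. Then some $A'\subseteq A$ has $\rho(A')\ge\lambda$ and $|A'|\le t\lambda^{50}$.*

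*Proof.* Put $f(x)=(1+1/\log x)/(8\lambda)$. Consider pairs $X\subseteq W$ with
$$W\setminus X\subseteq A,\quad N(W\setminus X)\subseteq X,\quad |W|\ge4t\lambda,\quad |X|\le f(|W|)|W|.$$
One such pair is $N(A)\subseteq N[A]$. Choose one with $n=|W|$ minimum. Then $\rho(W\setminus X)\ge\lambda$, so suppose that $n>t\lambda^{50}$. We work in the graph induced by $W$.

Every $B$ with $n/\ell^8\le|B|\le2n/3$ satisfies
$$\partial B\ge |B|/(50\lambda\log^2n).\tag{2}$$
Otherwise put $W_1=N[B]$, $W_2=W\setminus B$ and $X_i=(X\cap W_i)\cup N(B)$. Then $|W_1|\le0.7n$, and minimality gives
$$|X|+2\partial B\ge|X_1|+|X_2|>f(n)n+(f(0.7n)-f(n))|B|,$$
which implies (2). By (F3) and (2), $n\le t^4$. So the right side of (2) is at least $2\mu|B|$, where $\mu=\lambda^{-4}$.

Let $\Delta=t\ell^3$. By (F1), only $O(n/\ell^{2.5})$ vertices have degree above $\Delta$. By (F2), all but $o(n)$ vertices have at least $0.4t$ neighbours of degree at most $\Delta$. Hence there is a subgraph $G_0$ with all degrees in $[t/12,\Delta]$ and at least $tn/12$ edges.

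Make each vertex of $G_0$ a *terminal* independently with probability $p=\lambda^{-18}$. Give each terminal one of $L=p^2n/\ell$ labels uniformly at random. Let $F$ be the set of edges of $G_0$ joining terminals with distinct labels, where no other edge of $G_0$ has the same pair of labels.

Given that both ends of an edge are terminals, it fails to be in $F$ with probability $O(1/L+\Delta p/L+n\Delta p^2/L^2)=o(1)$. So some outcome has $|F|\ge p^2tn/13$, at most $2pn$ terminals, and at most $2p\Delta$ terminal $G_0$-neighbours at each vertex.

Declare the terminals *used* and all other vertices *live*. For each label in turn do the following.

1. While some live set $B$ with $0<|B|\le n/2$ has fewer than $\mu|B|$ live neighbours, remove $B$ and those neighbours from the live set. Afterwards the live graph has diameter $O(\ell/\mu)$.
2. Join all terminals with this label that have a live neighbour, using shortest paths to one live vertex. The vertices of these paths become used and cease to be live.

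At most $O(pn\ell/\mu)<\mu n/\ell^8$ vertices are ever used. The union $B^*$ of the removed sets $B$ therefore satisfies $\partial B^*<\mu|B^*|+\mu n/\ell^8$. By (2), its size never reaches $n/\ell^8$. So at most $3n/\ell^8$ vertices are not live at the end.

A terminal that was not joined has all its $G_0$-neighbours among these vertices. There are $O(pn/\ell^5)$ such terminals, and they meet $O(p^2tn/\ell^2)$ edges of $F$. We obtain a minor with at most $L$ vertices and $\Omega(t\ell L)$ edges, contrary to (F1). ∎

**Standing set-up.** If $|V(G)|\le t^{1+c}$, Theorem 8 holds with $Q=V(G)$. Otherwise Lemma 9 gives a set $A_0$ with $\rho(A_0)\ge t^{c/100}$ and $|N[A_0]|\le t^{1+c}$.

Let $J$ be an edge-maximal spanning subgraph of $G[N[A_0]]$ with maximum degree at most $q=\lfloor t^{0.9}\rfloor$. Let $U$ be its set of vertices of degree less than $q$. Every edge of $G[U]$ lies in $J$, so $\Delta(G[U])<q$. Delete these edges from $J$, and put
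$$H=G[N[A_0]]-E(G[U]).$$

From now on we work in $H$. The set $U$ is stable, every vertex outside $U$ has $J$-degree $q$, and every vertex of $A_0$ has degree at least $3t/2$. A *region* is a subset of $A_0$. **We assume for a contradiction that no region is reducible in $H$.**

## 6. Many pieces with common attachments

**Lemma 10.** *Let $P_1,\dots,P_M$ be disjoint regions avoiding a set $Z$, with $|P_j|\ge t/\ell^2$ and $|N(P_j)\setminus Z|\le\varepsilon t/2$. Then $M\le\ell^{10}(1+|Z|/t)$.*

*Proof.* Suppose not. By (F2), at least half of the $P_j$ contain fewer than $t/\ell^2$ vertices with at least $1.1t$ neighbours in $Z$. Keep only these sets, and remove those vertices from them. Each $H[P_j]$ is now nonempty with minimum degree at least $t/3$.

Put $s=t/\ell$. Lemma 6, applied in $H[P_j]$, gives an $(s,1)$-unbreakable set $Q_j$ with at most $2s$ neighbours in $P_j$. The graph $H[Q_j]$ has minimum degree at least $t/4$, so it has a $K_s$ minor by (F1). By Lemma 5,

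> (∗) any set of at most $s/2$ vertices of $Q_j$ roots a model in $H[P_j]$.

For each $j$, greedily assign to vertices of $Z$ an adjacent *partner* in $Q_j$, using each partner at most $\ell$ times. Stop when no assignment is possible or $2t$ have been made. Let $Z_j\subseteq Z$ be the set of assigned vertices.

It suffices to find $j$ and a model in $H-P_j$ rooted at all but $o(t)$ vertices of $Z_j$. Indeed, this forces $|Z_j|<2t$. Removing the at most $2t/\ell$ fully used partners from $Q_j$ then leaves a nonempty set whose neighbours in $Z$ all lie in $Z_j$. That set is reducible with $S_1=S_2$.

Maintain a partition of $Z$ into *clusters*, initially singletons, and sets $Z_j'\subseteq Z_j$, initially equal to $Z_j$. Call $j$ *live* while $|Z_j\setminus Z'_j|<s/20$. Each live $Z_j'$ will meet each cluster at most once.

Suppose two clusters are both met by between $1$ and $\ell^8$ live sets $Z_j'$. Then do the following.

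1. Choose one such $j$, with vertices $x,y\in Z_j'$ in the two clusters.
2. Merge the clusters, and *reserve* the partners of $x,y$ in $Q_j$ for the merged cluster.
3. Delete from $Z_j'$ all vertices having those partners.
4. From each other live set meeting both clusters, delete one of its two vertices in them.

Repeat as long as possible. There are at most $|Z|$ merges and $2\ell^8|Z|$ deletions. So fewer than $M/2$ indices die, and some index $j_0$ remains live.

For each live $j\ne j_0$, *select* each partner of $Z_j'$ independently with probability $\ell^{-2}$. Give a selected partner to the cluster of a random vertex of $Z_j'$ assigned to it.

The clusters of any two vertices of $Z_{j_0}'$ are both met by at least $\ell^8-1$ other live sets. In each such set, with probability at least $\ell^{-6}$, both clusters receive their partners or one receives their common partner. With high probability this happens somewhere for every pair, and each $Q_j$ has at most $s/2$ reserved or selected vertices.

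For each $j\ne j_0$, apply (∗) to these vertices and add each branch set to its cluster. Every cluster becomes connected, except for at most $s/20$ clusters that used a merge in $Q_{j_0}$. The remaining clusters meeting $Z_{j_0}'$ form the required model. ∎

**Corollary 11.** *For every region $A$ with $|A|\ge t$ there is $M\le2\ell^{10}(1+\partial A/t)$ such that all but $Mt$ vertices of $A$ can be partitioned into $M$ pairwise nonadjacent parts, each $(\varepsilon t/8,t/\ell^2)$-unbreakable in $H[A]$.*

*Proof.* Apply Lemma 6 in $H[A]$. At least half of the parts have at most $\varepsilon t/2$ neighbours in $A$. Apply Lemma 10 to them with $Z=N(A)$. ∎

## 7. Linking through random sets

Let $H'$ be an induced subgraph of $H$. A vertex is *rich* in $H'$ if it has at least $q/4$ $J$-neighbours there. A path is *rich* if its ends are rich and each of its edges has a rich end. An *$R$-path* is a path whose interior lies in $R$.

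The next lemma is related to the sampling results in [3] and the cut tests in [14].

**Lemma 12.** *Fix $0<p<1$. Partition $V(H')$ into blocks of size at most $t^{0.1}$, and let $R$ contain each block independently with probability $p$.*

*(a) If given sets $A,B$ are joined by $m$ disjoint rich paths, then with high probability they are joined by $p^{25}m-t^{0.8}$ disjoint $R$-paths.*

*(b) With high probability the same holds simultaneously for all $A,B,m$, with the bound $p^{25}m/22-t^{0.8}$.*

*Proof.* We may take $A,B$ to be the sets of ends of the paths.

For sets $X_0,Y_0$ of size at most $t^{0.12}$, let $X^*$ and $Y^*$ be the sets of rich vertices with a neighbour in $X_0$ and $Y_0$, respectively. For (a), also add $A$ to $X^*$ and $B$ to $Y^*$. Let $W$ be the set of the other rich vertices. Fix a largest family $\mathcal P$ of disjoint rich $X^*$–$Y^*$ paths whose interiors avoid $X^*\cup Y^*$.

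These paths have at most $3|\mathcal P|+2|W|$ vertices in total. By convexity, the expected number lying inside $R$ is at least $|\mathcal P|p^{3+2|W|/|\mathcal P|}$.

By the bounded differences inequality, this number and $|W\cap R|$ are within $t^{0.7}$ of their means, except with probability $O(e^{-t^{0.29}})$. So with high probability this holds for all $X_0,Y_0$. Likewise, every rich vertex has at least $pq/5$ $J$-neighbours in $R$.

Let $Z$ be a minimum $A$–$B$ separator in $H'[R\cup A\cup B]$, with sides $X\supseteq A\setminus Z$ and $Y\supseteq B\setminus Z$. Call a vertex *spoilt* if it lies in $Z$ or has at least $pq/10$ $J$-neighbours in $Z$. At most $11|Z|/p$ vertices are spoilt.

Each unspoilt rich vertex of $X$ has at least $pq/10$ neighbours in $X$. Random sampling gives a set $X_0\subseteq X$ of size at most $t^{0.12}$ containing a neighbour of each of them. Choose $Y_0\subseteq Y$ similarly. All vertices of $W\cap R$ are now spoilt, so
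$$p|W|\le11|Z|/p+t^{0.7}.$$
Also, every path of $\mathcal P$ lying inside $R$ meets $Z$.

If $|Z|<p^{25}|\mathcal P|-t^{0.8}$, the displayed inequality gives $|W|\le11|\mathcal P|$. Then at least $p^{25}|\mathcal P|-t^{0.7}$ paths of $\mathcal P$ lie inside $R$, a contradiction. Hence $|Z|\ge p^{25}|\mathcal P|-t^{0.8}$.

In (a), $|\mathcal P|\ge m$. In (b), the given paths with unspoilt ends show that $|\mathcal P|\ge m-11|Z|/p$, so either $|Z|\ge pm/22$ or $|\mathcal P|\ge m/2$. Menger's theorem finishes the proof. ∎

A *hub* is a model whose branch sets have size at most $t^{0.1}$, each with a designated *root* outside $U$. Since $U$ is stable and $|V(H)|\le t^{1.005}$, any model becomes a hub after discarding at most $t^{0.91}$ branch sets.

A set $A$ is *tidy* if every vertex of $A\setminus U$ is rich in $H[A]$. Every path in $H[A]$ with ends outside $U$ is then rich. The set $V(H)$ is tidy.

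**Lemma 13.** *For all $g,\eta>0$ there is $h$ such that the following holds for large $t$. Let a tidy set $A$ contain $h$ disjoint hubs of order $\theta\ge t/\ell$. Suppose any two disjoint sets of roots of the same size $w\ge\theta/h$ are joined by $\eta w$ disjoint paths in $H[A]$. Then $H[A]$ has a $K_{g\theta}$ minor.*

*Proof.* Let $h=s^2+s+2$ for a large prime $s$. Put
$$r=\lceil200\log^2h\rceil,\qquad p=1/(2r),\qquad b=\lfloor\eta p^{26}\theta/50\rfloor.$$
Take the branch sets and the remaining single vertices as blocks. Label the blocks independently and uniformly from $\{1,\dots,r\}\times\{\text{end},\text{inner}\}$.

With high probability every hub has at least $p\theta/2$ branch sets with each label. By Lemma 12(b), the following then holds for each $a\le r$ and any disjoint collections $I,I'$ of hubs. Their $(a,\text{end})$ roots are joined by $b\min(|I|,|I'|)$ disjoint paths with interiors labelled $(a,\text{inner})$.

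By max-flow min-cut, across any bisection of the hubs there are disjoint such paths, exactly $b$ of which end at each hub. Call a path together with its two end branch sets a *link*. We choose one bisection for each $a$. All the resulting links are disjoint.

The bisections come from the cut-matching argument of [6]. Suppose round $a$ has $bm_{ij}$ links between hubs $i$ and $j$. Consider the walk that, in this round, stays at $i$ with probability $1/2$ and moves to $j$ with probability $m_{ij}/2$. Let $x_i\in\mathbb R^h$ list the probabilities of being at $i$ from each starting hub, and put $\Phi=\sum_i\|x_i-\bar x\|^2$. By convexity, a round decreases $\Phi$ by at least $\frac12\sum_{i<j}m_{ij}\|x_i-x_j\|^2$.

Before each round, let $y_i$ be the inner product of $x_i$ with a common standard Gaussian vector. By Gaussian tails and the Paley–Zygmund inequality, with positive probability
$$(y_i-y_j)^2\le10\log h\,\|x_i-x_j\|^2\ \text{ for all }i,j,\qquad \sum_i(y_i-\bar y)^2\ge\Phi/2.$$
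Bisect at a median of the $y_i$. Then $\sum_{i<j}m_{ij}(y_i-y_j)^2\ge\Phi/2$, so $\Phi$ decreases by at least $\Phi/(40\log h)$. After $r$ rounds $\Phi\le h^{-4}$, and all transition probabilities are at least $1/(2h)$.

Send $b$ units from every hub along this walk, rounding down the amount on each trajectory. The traffic never exceeds the number of links. So each ordered pair of distinct hubs receives $b/(3h)$ *routes*, all disjoint. A route is a connected union of links containing a branch set of each of the two hubs.

Identify $h-1$ hubs with the points of a projective plane of order $s$. For each line and each point on it, form $b/(3h)$ connected sets, each using one route from that point to every other point of the line. Any two lines meet, so these sets are pairwise adjacent. There are at least $sb/4$ of them. This exceeds $g\theta$ when $s$ is large, because $1/p=O(\log^2s)$. ∎

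## 8. Hubs and small separations

**Lemma 14.** *There are a constant $0<\delta\le\varepsilon/8$ and a number $\Lambda$ with $\ell^{20}\le\Lambda\le t^{o(1)}$ such that every region $A$ with $\rho(A)\ge\Lambda$ contains a hub of order $\delta t$ with at most $\Lambda t$ vertices.*

*Proof.* Let $P(\theta,\lambda)$ say that every region with $\rho\ge\lambda$ contains a hub of order $\theta$. If $\rho(A)\ge\ell^3$, then by (F2) almost all vertices of $A$ have at least $0.4t$ neighbours in $A$. So (F1) gives $P(t/\ell,\ell^3)$.

Take $h$ from Lemma 13 with $g=7200$ and $\eta=1/2$. We show that
$$P(\theta,\lambda)\ \Longrightarrow\ P(3600\theta,\lambda^{60})$$
whenever $t/\ell\le\theta\le\varepsilon t/(8h)$ and $\ell^3\le\lambda\le t^{0.01}$.

Let $\rho(A)\ge\lambda^{60}$ and $x=\partial A+t$. Repeatedly delete vertices outside $U$ that are not rich in the current set. Each deletion reduces the number of $J$-edges leaving the set by at least $q/2$. After at most $2\partial A$ deletions we reach a tidy set $A'$. Corollary 11 divides it into $M\le6\ell^{10}x/t$ parts.

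Using Lemma 9 and $P(\theta,\lambda)$, greedily find $hM$ disjoint hubs of order $\theta$ in the union of the parts, each with at most $t\lambda^{50}$ vertices. This is possible because at most $\lambda^{55}x$ vertices of $A$ are ever unavailable, so the remainder has $\rho\ge8\lambda$.

Some part contains $h$ of these hubs. Its unbreakability gives the hypothesis of Lemma 13 in $H[A']$. This proves the implication.

Iterate until $\theta>\varepsilon t/(8h)$. The number $i$ of steps satisfies $3600^i=O(\ell)$, so the final $\lambda$ is $\ell^{O(\sqrt\ell)}=t^{o(1)}$. One more application of Lemma 9 bounds the size of the hub. ∎

From now on $\theta=\delta t$.

**Lemma 15.** *There is a constant $\kappa\ge1$ such that, for $\nu\ge t$, every region $A$ that is $(\kappa t,\nu)$-unbreakable in $H$ has $\rho(A)\le\Lambda^3(\nu/t)^2$.*

*Proof.* Put $\eta=1/100$. Let $h$ be twice the number given by Lemma 13 with parameters $4/\delta$ and $\eta/5$, and put $\kappa=2h^2$. Suppose $A$ is a counterexample. Then $|A|>\Lambda^3x\nu/t$, where $x=\partial A+\nu$.

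Call $B\subseteq V(H)$ *light* if $|B\cap A|<\nu$. By unbreakability, every $B$ with $\partial B\le\kappa t$ and $|B\cap A|\le|A|/2$ is light. A light set is *closed* if no light superset has smaller boundary.

Call $E\subseteq A$ *small* if $|E|\le|A|/(10\Lambda)$. By Lemma 14, $A\setminus E$ then contains any bounded number of disjoint hubs of order $\theta$, avoiding any bounded number of previously chosen ones.

*Step 1. Given $h$ disjoint hubs in $A$, all of order $\theta$ or all of order $\theta/2$, some light set $B$ with $\partial B\le0.4\eta h\theta$ contains at least half of the roots of each of at least $h/2$ hubs.*

Start with $B=\emptyset$. While the conclusion fails, there are $h/2$ hubs with at least $\theta/4$ roots each outside $B$. Since $H$ has no $K_t$ minor, Lemma 13 gives two sets of $w$ such roots separated by fewer than $\eta w/5$ vertices. One side of this separation is light, and we add it to $B$. This covers at least $w/2$ new roots and increases $\partial B$ by at most $\eta w/5$. Thus the bound on $\partial B$ is maintained, and $B$ remains light.

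*Step 2. There is a closed set $B_*$ with $\partial B_*\le h^2\theta$ such that, for every small $E$, some light $B\supseteq B_*$ satisfies*
$$\partial B\le\partial B_*+\eta\theta,\qquad |(B\cap A)\setminus E|\ge\theta/4.$$

Suppose not. We construct closed sets $\emptyset=B_0\subseteq\dots\subseteq B_h$ with $\partial B_j\le jh\theta$. Let $E_j$ witness the failure for $B_{j-1}$. By Step 1 there are a hub $\mathcal H_j$ of order $\theta/2$ in $A\setminus E_j$, disjoint from the earlier hubs, and a light set $I_j$ containing its roots with $\partial I_j\le h\theta$. Let $B_j$ be a light superset of $B_{j-1}\cup I_j$ with minimum boundary.

Apply Step 1 to $\mathcal H_1,\dots,\mathcal H_h$ to obtain $B$. By submodularity,
$$\partial(B\cap B_j)-\partial(B\cap B_{j-1})\ge\partial\bigl(B_{j-1}\cup(B\cap B_j)\bigr)-\partial B_{j-1}.$$
The right side is nonnegative because $B_{j-1}$ is closed. It exceeds $\eta\theta$ for at least $h/2$ indices, by the choice of $E_j$. Hence $\partial(B\cap B_h)\ge\eta h\theta/2$.

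But $B\cup B_h$ is light and $B_h$ is closed, so submodularity gives $\partial(B\cap B_h)\le\partial B\le0.4\eta h\theta$. This contradiction proves Step 2.

*Step 3. We contradict Lemma 10.*

Put $m=\ell^{11}x/t$. Since $m\nu\le|A|/(10\Lambda)$, Step 2 gives light sets $L_1,\dots,L_m\supseteq B_*$ with $\partial L_j\le\partial B_*+\eta\theta$. Each contains $\theta/4$ vertices of $A$ lying in no earlier one.

Let $a(v)$ count the $j$ with $v\in L_j$, and let $b(v)$ count those with $v\in N(L_j)$. Call $v$ *popular* if $a(v)+b(v)>m_0$, where $m_0=\eta m/h^2$.

For $1\le i\le m$, the set $\{v:a(v)\ge i\}$ has boundary at least $\partial B_*$, since otherwise it would be light and contradict closedness. A vertex $v$ in its neighbourhood satisfies $a(v)<i\le a(v)+b(v)$. Summing over $i>m_0$ shows that the popular vertices contribute at least $(m-m_0)\partial B_*$ to $\sum_v b(v)$. Therefore
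$$\sum_{v\text{ unpopular}}b(v)\le \eta m\theta+m_0\partial B_*\le2\eta m\theta.$$

Let $Z$ consist of $N(A)$ and the popular vertices of $A$, so $|Z|=O(x)$. Put
$$P_j=(L_j\cap A)\setminus Z,\qquad Y=\bigcup_j (N(P_j)\setminus Z),\qquad F_j=P_j\setminus\bigcup_{i<j}P_i.$$
Then $|Y|\le\sum_j|N(P_j)\setminus Z|\le2\eta m\theta$.

The sets $F_j\setminus Y$ are disjoint. A neighbour of $F_j\setminus Y$ outside $Z$ lies in $N(P_j)$ or in $F_j\cap Y$. So the numbers of such neighbours sum to at most $4\eta m\theta$. Also $|Z|+|Y|\le3\eta m\theta$.

Consequently at least $m/2$ of the sets $F_j\setminus Y$ have size at least $\theta/8$ and at most $\theta$ neighbours outside $Z$. This contradicts Lemma 10. ∎

**Corollary 16.** *For fixed $a>0$, every region $A$ with $\rho(A)\ge t^a$ contains a set $D$ with $|D|\ge t^{1+a/3}$ and $\partial D\le3\kappa t$.*

*Proof.* Apply Lemma 6 with $s=\kappa t$ and $\nu=t^{1+a/3}$. Applying Lemma 15 to each part gives $|A|-Ms\le t^{2a/3+o(1)}(\partial A+3Ms)$. Hence $Ms\ge\partial A$, and the parts have average boundary at most $3s$. ∎

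## 9. Tubes

Put $\tau=\theta/2$ and $\gamma=\delta/(480\kappa)$. A *tube of length $m$* consists of disjoint vertex sets
$$Y,\ Z,\qquad C_0,I_1,C_1,\dots,I_m,C_m$$
and hubs $\mathcal H_1,\dots,\mathcal H_m$ of order $\tau$ avoiding $Z$. The sets $C_0,I_1,\dots,C_m$ are regions, called *layers*. We require the following.

* **(T1)** Every neighbour of a layer other than $C_0,C_m$ lies in a consecutive layer or in $Y\cup Z$.
* **(T2)** Every branch set of $\mathcal H_j$ that avoids $Y$ lies in $I_j$.
* **(T3)** Whenever $|X|\le\tau/2$, the intact branch sets of all the hubs lie in one component of $H-Z-X$.

The sets $C_j$ are *cuts*, and the sets $T_j=C_{j-1}\cup I_j\cup C_j$ are *cells*. The *cost* of the tube is
$$|Y|+\gamma\Bigl(|Z|+\max_j|C_j|\Bigr).$$
Restricting to consecutive cells, or merging consecutive cells and keeping one of their hubs, gives a tube of no greater cost.

### 9.1 Finding a well-connected tube

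**Lemma 17.** *For every fixed $m$ there is a tube of length $m$ and cost at most $\tau/20$.*

*Proof.* We construct a chain $D_0\supseteq D_1\supseteq\cdots$ of any fixed length, with $\partial D_j\le3\kappa t$ and $|D_j|\ge t^{1+\Omega(1)}$. Corollary 16 supplies $D_0$.

Given $D_j$, take the largest part $Q_j$ from Corollary 11. It has $\rho(Q_j)\ge t^{\Omega(1)}$. Choose $\lceil6\kappa/\delta\rceil$ disjoint hubs in $Q_j$ by Lemma 14, and choose $D_{j+1}$ in the remainder by Corollary 16. One of these hubs has at least $\tau$ branch sets avoiding $N(D_{j+1})$. They form a hub in $Q_j\setminus N[D_{j+1}]$, which avoids every set $S_i=N(D_i)$.

For $i<j<k$ we have $S_i\cap S_k\subseteq S_j$. By Ramsey's theorem, pass to a subsequence, indexed $0,\dots,2m+1$, on which the numbers $|S_i\cap S_j|$ for $i\neq j$ differ by at most $\tau/(40(2m+1))$. Put
$$Z=S_0\cap S_{2m+1},\qquad Y=\bigcup_j(S_j\cap S_{j+1})\setminus Z,$$
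$$C_j=S_{2j+1}\setminus(Y\cup Z),\qquad I_j=D_{2j-1}\setminus(N[D_{2j+1}]\cup Y).$$
Then $|Y|\le\tau/40$, so the cost is at most $\tau/20$.

Since $N[D_{j+1}]\setminus(Y\cup Z)\subseteq D_j$, (T1) holds. The hubs chosen in the sets $D_{2j-1}$ satisfy (T2). They all lie in $Q_0$, and $Z$ avoids $D_0$. So the unbreakability of $Q_0$ in $H[D_0]$ gives (T3). ∎

Call a vertex *deficient* if it has at least $q/2$ $J$-neighbours in $Y\cup Z$.

**Lemma 18.** *Fix $m\ge2$ and $0<\xi\le\delta/100$. There are a tube of length $m$ and a number $\sigma$ with $\tau/5\le\sigma\le12\kappa t$ such that $|Y|\le\tau/20$, $|Z|\le12\kappa t$, every cut has size at most $\sigma$, and the following hold.*

*(i) The layers contain $\sigma-\xi t$ disjoint $C_0$–$C_m$ paths.*

*(ii) The layers contain at most $\xi t$ deficient vertices.*

*(iii) Let $X\subseteq T_j$ with $|X|\le\gamma\tau/20$. Let $K$ be the component of $H[T_j]-X$ containing the branch sets of $\mathcal H_j$ that avoid $X\cup Y$. Then at most $2|X|/\gamma+2\xi t$ vertices of each of $C_{j-1},C_j$ lie outside $K$, and at most that many vertices of $Z$ have no neighbour in $K$.*

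*Proof.* Let $f(n)$ be the minimum cost of a tube of length $n$. For every fixed $n$ it lies in $[0,\tau/20]$. So for any fixed function $F$ there is a bounded $n\ge2$ with $f(F(n))\le f(n)+\gamma\xi t$.

Take $F$ growing sufficiently fast and a cheapest tube of length $F(n)$. Let $\sigma$ be its largest cut size. The cost gives the stated upper bounds. Applying (T3) to $Y\cup C_0\cup C_1$ gives $\sigma\ge\tau/5$.

There are at most $26\kappa t$ deficient vertices. So we can find $n+1$ intervals of $2nm$ cells, separated by other cells, each containing at most $\xi t$ deficient vertices.

Suppose each interval had a separator of size less than $\sigma-\xi t$ between its end cuts. These separators would be the cuts of a tube of length $n$ and cost less than $f(n)$. So one interval is crossed by $\sigma-\xi t$ disjoint paths. Merge its cells in groups of $2n$. This gives (i) and (ii).

For (iii), one of $K$ and $T_j\setminus(X\cup K)$ contains the surviving branch sets of at least $n$ of the $2n$ original hubs in $T_j$. Call this set $K'$, and call the other $K''$. Fix $\sigma-\xi t$ disjoint paths across $T_j$, and suppose $a$ of them lie in $K''$. Suppose $z$ vertices of $Z$ have no neighbour in $K'$.

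Intersect the original layers with $K'$, add $X$ to $Y$, and drop these $z$ vertices from $Z$. After merging cells this gives a tube of length $n$ whose cuts have size at most $\sigma-a$. Comparing costs yields
$$a+z\le|X|/\gamma+\xi t.$$
Each end cut of $T_j$ has at most $a+|X|+\xi t$ vertices outside $K'$. Thus (iii) holds for $K'$.

If $K=K''$, then $Y\cup X\cup(K\cap(C_{j-1}\cup C_j))$ has size at most $\tau/2$ and separates two original hubs in $H-Z$. This contradicts (T3), so $K=K'$. ∎

We record one consequence of (iii).

> **(iv)** In each cell $T_j$, all but $2\xi t$ vertices $z\in Z$ can be given a path $P_{z,j}$ from a neighbour of $z$ to the root of a branch set of $\mathcal H_j$ avoiding $Y$, with each vertex on at most $\gamma^{-2}$ paths.

To see this, apply max-flow min-cut with unit supplies on $Z$ and vertex capacities $\gamma^{-2}$ on $T_j$. Consider a cut using $X\subseteq T_j$. If $|X|>\gamma\tau/20$, its capacity is at least $|Z|$. Otherwise its capacity is at least $|Z|-2\xi t$ by (iii).

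### 9.2 Making the boundary into cliques

Put $p=\varepsilon/(10^4\kappa)$. Choose constants in the following order: $\zeta$ sufficiently small, then $\xi$ sufficiently small, then $n$ sufficiently large. The constants implicit in $O(\cdot)$ below do not depend on $\zeta,\xi,n$.

A *stretch* is a union of $4n$ consecutive cells. Take a tube from Lemma 18 long enough to contain, disjointly and in this order between $C_2$ and $C_{m-2}$:

* $\lceil24\kappa/\zeta\rceil^2$ *left* stretches;
* cuts $C_a$ and $C_b$ with $b=a+d+1$;
* the same number of *right* stretches.

Let $Q$ be the union of the layers strictly between $C_a$ and $C_b$. We will show that $Q$ is reducible.

In each stretch, *mark* every fourth cell, starting with the second. Put $T_j^+=T_{j-1}\cup\dots\cup T_{j+2}$.

Discard the hub branch sets that meet $Y$. Partition the union $T$ of the layers into blocks: the remaining branch sets and single vertices. Reserve each block independently with probability $p$, and let $R$ be the reserved set.

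Call $z\in Z$ *lucky at $j$* if $P_{z,j}$ exists and its first two vertices, or its only vertex, lie in $R$. With positive probability all of the following hold.

1. Every hub has at least $p\tau/2$ reserved branch sets, and Lemma 12(b) holds in every $H[T_j^+]$.
2. There are $\sigma-\varepsilon t/20$ disjoint $C_2$–$C_{m-2}$ paths in $T\setminus R$. Call them *lanes*.
3. In each stretch, all but $5\xi t$ vertices of $Z$ are lucky in at least $p^2n/4$ marked cells.

The first property holds with high probability.

For the second, discard the paths in (i) that contain deficient vertices. Trim at most two vertices from each end of the others so that they become rich in $H[T]$. Apply Lemma 12(a) to $T\setminus R$, noting that $(1-p)^{25}\sigma\ge\sigma-0.03\varepsilon t$.

For the third, at most $4\xi t$ vertices lack a path in more than half of the marked cells of a given stretch. Every other vertex fails with probability at most $e^{-p^2n/16}$, by independence between marked cells. Markov's inequality now suffices.

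Fix such an outcome. The *left tokens* are the single vertices of $Z$ and the initial segments of the lanes up to their first vertex in $C_a$. They are disjoint connected sets avoiding $R\cup Q$. Lane tokens count as lucky everywhere.

**Claim A.** *Let $T_j^+$ lie in a left stretch, and let $X\subseteq R\cap T_j^+$ with $|X|\le2\zeta t$. Let $G_X$ be the component of $H[R\cap T_j^+]-X$ containing the intact reserved branch sets of $\mathcal H_j$. Then $G_X$ also contains those of $\mathcal H_{j+1}$. It is adjacent to all but $O(|X|+\xi t)$ of the left tokens that are lucky at $j$.*

*Proof.* Let $A$ consist of the vertices of $(T_j\cup T_{j+1})\setminus U$ outside $N[V(G_X)]$. Let $B$ be the set of roots of the intact reserved branch sets of $\mathcal H_j$.

Every $A$–$B$ $R$-path in $H[T_j^+]$ meets $X$. Every $A$–$B$ path in $H[T_j\cup T_{j+1}]$ without deficient vertices is rich in $H[T_j^+]$. So by Lemma 12(b), (ii) and Menger's theorem, some set $X'$ of size $O(|X|+\xi t)$ separates $A$ from $B$ in $H[T_j\cup T_{j+1}]$. Include $X$ in $X'$. By the choice of $\zeta$ and $\xi$, we have $|X'|\le\min(\gamma\tau/100,\ p\tau/4)$.

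Let $K_j,K_{j+1}$ be the components given by (iii) after deleting $X'$ from the two cells. Since $|C_j|\ge\sigma-\xi t$, they meet in $C_j$. Their union is connected and meets $B$, so it avoids $A$.

Thus every vertex of $(K_j\cup K_{j+1})\setminus U$ lies in $G_X$ if it is reserved, and has a neighbour in $G_X$ otherwise. Applying this to a reserved root of $\mathcal H_{j+1}$ whose branch set avoids $X'$ proves the first assertion.

Each lane token contains an edge from $C_{j-1}$ to $I_j$. By (iii), all but $O(|X'|+\xi t)$ of these edges lie in $K_j$. Each has an end outside $U$, so the corresponding tokens are adjacent to $G_X$.

Finally, for all but $O(|X'|)$ lucky vertices $z$, the path $P_{z,j}$ and its terminal branch set avoid $X'$, and therefore lie in $K_j$. The first two vertices of this path are reserved and one of them is outside $U$. If the path has just one vertex, that vertex is a reserved root. In either case $z$ is adjacent to $G_X$. ∎

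**Claim B.** *Let $L$ be a set of at most $2\zeta t$ left tokens. All but $O(\xi t)$ of them can be extended to disjoint, connected, pairwise adjacent sets, using only reserved vertices of any one prescribed left stretch.*

*Proof.* Let $R'$ be the reserved part of the stretch, and let $X\subseteq R'$ with $|X|\le2\zeta t$. By Claim A, the intact reserved branch sets in the marked cells lie in one component of $H[R']-X$. Say that $X$ *cuts off* the tokens not adjacent to this component.

Suppose $X$ cuts off $y$ tokens. Each vertex lies in $T_j^+$ for at most two marked $j$. Summing Claim A over the marked cells and using property 3 gives
$$(y-5\xi t)\,p^2n/4\le O(|X|+n\xi t).$$
Since $n$ is large, it follows that
$$y\le|X|/2+O(\xi t).\tag{3}$$

Choose a maximal $L'\subseteq L$ that can be cut off by at most $|L'|$ vertices. By (3), $|L'|=O(\xi t)$. By maximality, no nonempty $L''\subseteq L\setminus L'$ can be cut off by at most $|L''|$ vertices.

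Contract each token of $L\setminus L'$ to a vertex, and consider the graph on these vertices and $R'$. A marked hub has at least $p\tau/2\ge2|L|$ reserved branch sets. The preceding paragraph is the separation hypothesis of Lemma 5, which gives the required model. ∎

Divide the at most $24\kappa t$ left tokens into $\lceil24\kappa/\zeta\rceil$ groups of size at most $\zeta t$. Apply Claim B to each pair of groups, using a different left stretch for each pair. All but $O(\xi t/\zeta^2)\le\varepsilon t/10$ of the left tokens become pairwise adjacent.

Do the same in the right stretches, using $Z$ and the final segments of the lanes from their last vertex in $C_b$.

Let $Z'$ be the set of vertices of $Z$ that survive on both sides. Let $S_1$ consist of $Z'$ and the ends in $C_a$ of the surviving left lane tokens. Define $S_2$ in the same way at $C_b$. The extended tokens give disjoint connected sets $B_v$ in $H-Q$, where for $v\in Z'$ we take the union of its two extensions. For each $i$, the sets $B_v$ with $v\in S_i$ are pairwise adjacent.

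Since $N(Q)\subseteq Y\cup Z\cup C_a\cup C_b$,
$$|N(Q)\setminus(S_1\cup S_2)|\le \frac{\tau}{20}+2\cdot\frac{\varepsilon t}{20}+2\cdot\frac{\varepsilon t}{10}\le\varepsilon t.$$
By (T1), every path in $H[Q]$ from a neighbour of $C_a$ to a neighbour of $C_b$ has length at least $d$.

Hence $Q$ is a reducible region, contrary to the standing assumption. This proves Theorem 8, and with it Theorems 3 and 1 and Corollary 4. ∎
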